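\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\tC}{\tilde C}
\newcommand{\ph}{\varphi}

\title{One additional conservation law implies infinitely many:\\
evolution systems with an irreducible dispersion relation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An integrability criterion is proved for analytic evolution systems in one space variable, of any order and with any number of dependent variables. The main hypothesis is that the dispersion relation at a constant solution is irreducible and nonlinear. Under two further nondegeneracy conditions, on short and on long waves, one symmetry beyond the translations forces an infinite commuting hierarchy of local symmetries. For Hamiltonian systems, one additional local conservation law forces infinitely many in involution. The system need not be polynomial or scaling invariant, and no list of equations is used. The proof shows that the additional symmetry organizes the three-wave interactions, if there are any, into a finite root system of type $A$, $D$ or $E$.
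\end{abstract}

\section{Introduction}

A partial differential equation is commonly called integrable when it has local conservation laws, or symmetries, of arbitrarily high order. The direct method of Anco and Bluman \cite{AB} finds all conservation laws up to a prescribed order. A basic problem is therefore to know what such a finite calculation proves about all orders.

For the Klein--Gordon equations $u_{tx}=g(u)$, it is shown in Ref.~\cite{AB} that one second-order conservation law implies infinitely many. The argument lists the equations that have such a law and recognizes each as integrable. The corresponding list for symmetries of any order is due to Zhiber and Shabat \cite{ZhS}. Fokas \cite{Fo} conjectured that in general one higher symmetry of a scalar equation, or $m$ higher symmetries of an $m$-component system, imply infinitely many. Sanders and Wang \cite{SW} proved this for homogeneous polynomial scalar equations of positive weight.

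For systems the conjecture is false. Bakirov's system has exactly one higher symmetry \cite{BSW}, and there is a two-component system with exactly two \cite{KS}. Both examples are triangular. The positive results known to us concern polynomial two-component systems with a homogeneous linear part. Novikov and Wang \cite{NW}, and Mikhailov, Novikov and Wang \cite{MNW}, treat classes of odd order. They show that one symmetry suffices, provided that the quadratic part of the determining equation has infinitely many solutions. Shi \cite{Shi} obtains one-symmetry theorems for the linear part $(u_{xxxx},-v_{xxxx})$. For general Hamiltonian wave systems, Zakharov and Schulman \cite{ZS} derived infinitely many invariants from one additional invariant, but these are power series in Fourier amplitudes and need not be local.

In this paper we prove a one-symmetry theorem and a one-conservation-law theorem for any number of components, any order, and arbitrary analytic nonlinearities. Triangular systems are excluded by requiring the dispersion curve to be irreducible. The proof has four steps.

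(1) Evaluate the determining equation on sums of plane waves. Given one additional symmetry, only resonances of three waves can obstruct a further symmetry.

(2) Show that the interacting resonant triples form finite root systems.

(3) Use this finiteness to construct infinitely many formal symmetries.

(4) Prove that each formal symmetry has finite order and converges, and recover the conserved densities.

Step (1) uses the symbolic calculus of Gel'fand and Dikii \cite{GD}, and the idea of Sanders and Wang \cite{SW} that a known symmetry removes obstructions to a new one. Web geometry was applied to resonance invariants by Balk and Ferapontov \cite{BF}. Step (2) is the main new point, and it replaces the Diophantine analysis of the earlier work. It starts from a cancellation of poles of the kind familiar in affine Toda theory, for which see Dorey and Polvara \cite{DP}. Step (4) adapts the formal symmetry calculus \cite{MSY} and Poincar\'e's convergence argument for normal forms.

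In Sec.~\ref{results} we state the theorems and give examples. Steps (1) and (2) are carried out in Sec.~\ref{analysis}, and steps (3) and (4) in Sec.~\ref{construction}.

\section{Classification results}\label{results}

\subsection{Dispersive evolution systems}

Consider a system
\begin{equation}\label{sys}
u_t=F(u,u_1,u_2,\dots),\qquad u=(u^1,\dots,u^m),\qquad u_a=\partial_x^au,
\end{equation}
with a constant solution, which we shift to $u=0$. All differential functions are analytic germs at the origin in finitely many $u^i_a$, with no explicit dependence on $t,x$. We allow complex values; for a real system one takes real and imaginary parts. The Fr\'echet derivative of $F$ is $F'$, and its adjoint is $F'^*$.

By a \emph{symmetry} we mean a solution $Y$ of the determining equation
\begin{equation}\label{symm}
D_tY=F'Y,\qquad Y(0)=0 .
\end{equation}
The translations $Y=u_x$ and $Y=F$ are always solutions. Conservation laws are counted through the multipliers $\Lambda=\delta T/\delta u$ of their densities $T$. The determining system and construction formula are \cite{AB,Ol}
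\begin{equation}\label{mult}
D_t\Lambda+F'^*\Lambda=0,\qquad \Lambda'=\Lambda'^*,\qquad T=\int_0^1u\cdot\Lambda[\lambda u]\,d\lambda .
\end{equation}

Let $L(D_x)u$ be the linear part of $F$. The \emph{dispersion curve} is
\[
C=\{p=(k,\omega)\in\C^2:\ P(k,\omega)=0\},\qquad P=\det(\omega-L(k)).
\]
We make three assumptions.

\begin{itemize}
\item[(H1)] \emph{Irreducibility.} $P$ is irreducible over $\C$, and $C$ is not a line.

\item[(H2)] \emph{Short waves.} There are integers $n\ge1$ and $w_i\ge0$ such that $F^i$ depends on $u^j_a$ only for $a\le n+w_i-w_j$. Near the origin, the leading matrix $A=(\partial F^i/\partial u^j_{n+w_i-w_j})$ is diagonalizable, with eigenvalues of constant multiplicities. (Entries with a negative subscript are zero.) If $n\ge2$, then $A$ is invertible.

\item[(H3)] \emph{Long waves.} One of the following holds.
\begin{itemize}
\item[(a)] The origin is not on $C$, or is a smooth point of $C$.
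\item[(b)] Zero is a semisimple eigenvalue of $L(0)$. For each row vector $\ell$ with $\ell L(0)=0$, the quadratic part of $\ell F$ is a total $x$ derivative. The curve $C$ has no centre of symmetry except possibly the origin.
\end{itemize}
\end{itemize}

Our results are the following three theorems. In each, (H1)--(H3) are assumed.

\begin{theorem}\label{T1}
If the system \eqref{sys} has one symmetry $X$ that is not a linear combination of $u_x$ and $F$, then it has symmetries of arbitrarily high order. All of its symmetries commute. Thus its symmetry algebra has dimension $2$ or $\infty$.
\end{theorem}

We call \eqref{sys} \emph{Hamiltonian} if $F=J\,\delta H/\delta u$, where $J=J(D_x)$ is a skew-adjoint matrix differential operator with constant coefficients and $\det J(k)\not\equiv0$. This includes the Legendre transforms of nondegenerate Lagrangian systems.

\begin{theorem}\label{T2}
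Let \eqref{sys} be Hamiltonian, and put $m_0=\dim\ker L(0)$. If the system has more than $m_0+2$ independent local conservation laws, then it has infinitely many, of unbounded order and pairwise in involution. The same conclusion holds if it has a symmetry $X$ as in Theorem~\ref{T1}.
\end{theorem}

The third theorem gives the structure behind the first two. Let $e_p$ be a nonzero eigenvector of $L(k)$ with eigenvalue $\omega$, depending rationally on $p\in C$. Two plane waves $e_pe^{kx+\omega t}$, with exponents $p$ and $q$, force a wave with exponent $p+q$ through the quadratic part of $F$. Its amplitude $\Phi(p,q)$, given by Eq.~\eqref{Phi} below, is a rational function on $C\times C$.

Fix a countable algebraically closed field $K_0\subset\C$ containing the Taylor coefficients of $F$ and $X$, and take $e_p$ defined over $K_0$. Call $p\in C$ \emph{transcendental} if $p\notin K_0^2$. This omits only countably many points. We say that $p$ and $q$ \emph{interact}, and write $p\sim q$, if $p$, $q$ and $p+q$ are transcendental points of $C$ and $\Phi$ is singular at $(p,q)$.

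\begin{theorem}\label{T3}
Suppose that \eqref{sys} has a symmetry $X$ as in Theorem~\ref{T1}, and that some pair interacts. Then the transcendental points of $C$ are partitioned into finite sets $\Delta$ with the following properties. For a suitable inner product on the lattice $\Z\Delta$, the set $\Delta$ is an irreducible root system of type $A$, $D$ or $E$, of rank at least two. Moreover, $p\sim q$ iff $p$, $q$ and $p+q$ lie in the same $\Delta$.
\end{theorem}

\subsection{Examples}

The hypotheses hold for every scalar equation $u_t=F(u,\dots,u_n)$ with $n\ge2$, $F(0)=0$ and $F_{u_n}(0)\ne0$, since $C$ is then the graph of a polynomial.

Next consider the wave equations
\[
u_{tt}=c(u)(c(u)u_x)_x-g(u),\qquad g(0)=0,\quad c(0)g'(0)\ne0,
\]
which combine two of the classes studied in Ref.~\cite{AB}. In the variables $(u,u_t)$ we have $n=1$, $w=(0,1)$, $P=\omega^2-c(0)^2k^2+g'(0)$ and $m_0=0$. Any conservation law independent of energy and momentum therefore implies infinitely many. For the Tzitzeica equation, $\Delta=\{\zeta p:\zeta^6=1\}$ is of type $A_2$.

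For Hamiltonian systems with $J=\eta D_x$, where $\eta$ is a constant invertible symmetric matrix, (H3)(b) holds automatically and $m_0=m$. The $m+2$ evident conserved quantities are the components of $u$, the momentum and the energy. Under (H1) and (H2), one more is enough. An instance is
\[
u_t=v_x,\qquad v_t=D_x(\delta W/\delta u),\qquad W=W(u,u_x),\quad W_{uu}(0)\,W_{u_xu_x}(0)\ne0 .
\]
This class contains the Boussinesq equation and the equations of capillary fluids in Lagrangian coordinates.

Irreducibility cannot be omitted from Theorem~\ref{T1}. The system $u_t=u_4+(v^2)_x$, $v_t=v_4/5$ satisfies (H2) and (H3). Its symmetries obey the same divisibility condition as those of Bakirov's system, which has $v^2$ in place of $(v^2)_x$, because $k_1+k_2$ is prime to $5(k_1+k_2)^4-k_1^4-k_2^4$. So it has exactly one higher symmetry \cite{BSW}.

We do not treat reducible curves. In particular, the results of Refs.~\cite{MNW,Shi} for diagonal linear parts are complementary to ours. We do not know whether (H3) can be removed.

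\section{Analysis of the determining equation}\label{analysis}

\subsection{Plane-wave splitting}

We start with two consequences of the hypotheses.

\medskip\noindent
(T) \emph{If $p+c\in C$ for infinitely many $p\in C$, then $c=0$.}

Indeed, $C+c=C$ by irreducibility. For $c\neq0$ the curve would meet a line in infinitely many points.

\medskip\noindent
(P) \emph{Let $\varpi=v\sigma+O(\sigma^2)$. For all but finitely many $v$, the matrix $(\varpi-L(\sigma))^{-1}$ has at most a simple pole at $\sigma=0$. Under \textup{(H3)(b)} its residue annihilates the range of $L(0)$.}

Under (a), $P(\sigma,\varpi)$ vanishes to order at most one. Under (b), split off holomorphically the block of $L(\sigma)$ belonging to the eigenvalue zero. This block has the form $\sigma V(\sigma)$, and it suffices that $v$ is not an eigenvalue of $V(0)$.

\medskip
A \emph{formal symmetry} is a solution $Y=Y_1+Y_2+\cdots$ of Eq.~\eqref{symm}, where $Y_N$ is a differential polynomial homogeneous of degree $N$. No bound on the orders of the $Y_N$ is assumed. We identify $Y_N$ with its \emph{symbol} $Y_N(v_1,\dots,v_N)$, the coefficient of $\epsilon_1\cdots\epsilon_N$ in $Y_N[\sum\epsilon_iv_ie^{k_ix}]$ at $x=0$. The symbol is multilinear in the $v_i\in\C^m$, polynomial in the $k_i$, and symmetric in the pairs $(k_i,v_i)$. Every such expression is a symbol.

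The linear part of $Y$ is a polynomial matrix $\hat\ph(k)$ commuting with $L(k)$. By (H1), $L(k)$ has simple eigenvalues for generic $k$. Hence $\hat\ph(k)e_p=\ph(p)e_p$ for a rational function $\ph$ on $C$, and $\ph$ determines $\hat\ph$.

Take generic points $p_1,\dots,p_N\in C$ and put $e_i=e_{p_i}$. For a set $S$ of indices, let $p_S,k_S,\omega_S,\ph_S$ be the sums over $i\in S$ of $p_i,k_i,\omega_i,\ph(p_i)$. By (T), $p_S\notin C$ when $|S|\ge2$. So, with $\epsilon_i^2=0$, the system has a unique solution
\[
u=\sum_{S\neq\emptyset}\Big(\prod_{i\in S}\epsilon_i\Big)\Phi_S\,e^{k_Sx+\omega_St},\qquad\Phi_i=e_i .
\]
Its coefficients are determined by
\begin{equation}\label{Phi}
(\omega_S-L(k_S))\Phi_S=\sum F_j(\Phi_{S_1},\dots,\Phi_{S_j}),
\end{equation}
where the sum is over the partitions of $S$ into $j\ge2$ parts. In particular $\Phi_{12}=\Phi(p_1,p_2)$.

Put $\partial_\ph=\sum\ph(p_i)\epsilon_i\partial/\partial\epsilon_i$. If $Y$ is a formal symmetry, then $Y[u]$ and $\partial_\ph u$ solve the linearized equation and have the same first-order terms. They are therefore equal, which means that
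\begin{equation}\label{Y}
(\ph_S-\hat\ph(k_S))\Phi_S=\sum Y_j(\Phi_{S_1},\dots,\Phi_{S_j}).
\end{equation}

\begin{lemma}\label{split}
Let $\hat\ph$ be a polynomial matrix commuting with $L$. Then Eq.~\eqref{Y} recursively defines symbols $Y_N$ that are rational in the $k_i$. A formal symmetry with linear part $\hat\ph$ exists iff all $Y_N$ are polynomial, and it is then unique. Any two formal symmetries commute.

If $Y_2,\dots,Y_{N-1}$ are polynomial and $\hat\psi$ is the linear part of a formal symmetry, then
\begin{equation}\label{ad}
\sum_iY_N(v_1,\dots,\hat\psi(k_i)v_i,\dots,v_N)-\hat\psi(k_1+\dots+k_N)Y_N(v_1,\dots,v_N)
\end{equation}
is polynomial.
\end{lemma}

\begin{proof}
Eq.~\eqref{Y} gives $Y_N$ on eigenbases. The resulting multilinear map is algebraic and single-valued in the $k_i$, hence rational.

Let $Z$ be a formal symmetry with linear part $\hat\psi$. On the solutions $u$ we have $Y'Z=\partial_\psi\partial_\ph u=Z'Y$. By induction on the degree, every homogeneous part of $Y'Z-Z'Y$ vanishes on generic plane waves, and so is zero. Its part of degree $N$ is \eqref{ad} plus terms involving only $Y_1,\dots,Y_{N-1}$ and $Z$. The choice $Z=F$ gives Eq.~\eqref{symm}.
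\end{proof}

We record the quadratic case in a form that does not need an eigenbasis for the first argument. Let $p,p_0\in C$ have wave numbers $k,k+\sigma$, with $k$ generic and $\sigma$ small. Let $\ell$ be a left eigenvector at $p_0$. Define row vectors
\[
b=\ell F_2(\cdot,e_p),\qquad y=\ell Y_2(\cdot,e_p),
\]
where the first argument has wave number $\sigma$. Let $\delta\omega$ and $\delta\ph$ be the increments of $\omega$ and $\ph$ from $p$ to $p_0$. Then Eqs.~\eqref{Phi} and \eqref{Y} give
\begin{equation}\label{quad}
y\,(L(\sigma)-\delta\omega)=b\,(\hat\ph(\sigma)-\delta\ph).
\end{equation}

From now on, $\hat\psi$ is the linear part of the given symmetry $X$. The joint eigenvalues of $L(k)$ and $\hat\psi(k)$ form an irreducible space curve $\tC$, with points $\tilde p=(k,\omega,\psi)$. Define the resonance variety
\[
R_N=\{(\tilde p_1,\dots,\tilde p_N,\tilde p_0)\in\tC^{N+1}:\ \tilde p_1+\dots+\tilde p_N=\tilde p_0\}.
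\]

The operators \eqref{ad} formed with $L$ and with $\hat\psi$ commute. Their joint eigenvalues are $(\sum\omega_i-\omega_0,\ \sum\psi_i-\psi_0)$. Hence some linear combination of them is invertible at each point that does not lie under $R_N$. Likewise, $\Phi_S$ satisfies both Eq.~\eqref{Phi} and Eq.~\eqref{Y} for $X$. We obtain the following rule.

\medskip\noindent
(R) \emph{If the lower symbols are polynomial, then each polar hypersurface of $Y_N$ is the projection of a component of $R_N$ of dimension $N-1$. Where all eigenvalues are simple, the same holds for each entry of $Y_N$ in the eigenbases, with the points belonging to that entry. Similarly, $\Phi_S$ is holomorphic off $R_{|S|}$ wherever the $\Phi_{S'}$ with $S'\subsetneq S$ are holomorphic.}

\medskip
There are two cases to consider.

\medskip\noindent\emph{Case (i): $\psi=a_0+a_1k+a_2\omega$.}
Here $a_0\ne0$, since otherwise $X=a_1u_x+a_2F$ by uniqueness. Then $R_N$ is empty for all $N\geq2$. Thus no pair interacts, and every polynomial $\ph(k,\omega)$ gives a formal symmetry with $\hat\ph=\ph(k,L(k))$.

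\medskip\noindent\emph{Case (ii): $\tC$ lies in no plane.}
We assume this case until the end of Sec.~\ref{formal}.

\subsection{Resonances of four or more waves}

\begin{lemma}\label{many}
Let $N\ge3$, and let $Z$ be a component of $R_N$ of dimension at least $N-1$. Then $N=3$ and $\tC=-\tC$. After a permutation of $1,2,3$, the component is given by $\tilde p_2=-\tilde p_1$, $\tilde p_0=\tilde p_3$.
\end{lemma}

We call these components \emph{trivial}. The proof uses the converse of Abel's theorem, due in this case to Lie; see Ref.~\cite{Gr}. Its statement is as follows. Let four analytic arcs in the plane meet a line transversally at distinct points, and let each arc carry a nonzero holomorphic $1$-form. Suppose that the sum of these forms, pulled back by intersection to the space of nearby lines, is zero. Then the arcs lie on a quartic curve, and the forms are restrictions of one rational form on that curve.

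\begin{proof}
Put $\gamma=d\tilde p/dk=(1,d\omega/dk,d\psi/dk)$. Since $\tC$ is not planar, $\gamma$ traces an irreducible plane curve $\Gamma$ that is not a line.

Let $M$ be the set of indices $i\in\{0,\dots,N\}$ for which $p_i$ is nonconstant on $Z$. At a generic point of $Z$ we have
\begin{equation}\label{gauss}
\sum_{i\in M}\pm\gamma_i\,dk_i=0,
\end{equation}
with a minus sign only for $i=0$. So these $\gamma_i$ span a space of dimension at most $|M|-\dim Z\le2$.

If they were all equal, one $p_i$ would determine the others up to finitely many choices, and $\dim Z\le1$. Hence they span dimension two. Then $|M|=N+1$, and the points $\gamma_i\in\Gamma$ lie on a unique line. This line determines the $p_i$ up to finitely many choices. Therefore $\dim Z=2$, $N=3$, and the line is generic.

Suppose that the four $\gamma_i$ are distinct. Apply the converse of Abel's theorem to $dk_1,dk_2,dk_3,-dk_0$. It gives a rational form on $\Gamma$ whose pullback to $C$ equals $dk$ near $p_1$ and $-dk$ near $p_0$. This is impossible on an irreducible curve.

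Suppose that exactly three are distinct, and let $\gamma_i,\gamma_j$ be the two that are not repeated. Three distinct collinear points satisfy only one linear relation, so Eq.~\eqref{gauss} makes $dk_i$ and $dk_j$ proportional. But $\gamma_i$ and $\gamma_j$ determine the line, so $k_i,k_j$ are coordinates on $Z$. This is again a contradiction.

Thus there are two distinct values. The terms of Eq.~\eqref{gauss} with each value sum to zero. As no $p_i$ is constant, they form two pairs. We may take $p_0-p_3$ to be constant, and it is zero by (T). The assertion follows.
\end{proof}

\begin{lemma}\label{trivial}
Suppose $\tC=-\tC$. Then $\Phi_{123}$ has at most a simple pole along each trivial component. If $\ph$ is odd on $C$ and $Y_2$ is polynomial, then $Y_3$ is polynomial.
\end{lemma}

\begin{proof}
Work near a generic point of the surface $p_2=-p_1$, which has local equation $\sigma=k_1+k_2=0$. There $\Phi_{13}$ and $\Phi_{23}$ are holomorphic. Use the notation of Eq.~\eqref{quad}, with $p=p_3$ and with $p_0$ on the same branch. Let $v_i$ and $\ph_i'$ be the values of $d\omega/dk$ and $d\ph/dk$ at $p_i$.

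The only small eigenvalue of $\omega_{123}-L(k_{123})$ is
\[
\omega_{12}-\delta\omega=(v_1-v_3)\sigma+O(\sigma^2).
\]
By (R), the only entry of $Y_3$ to be examined is $\ell Y_3(e_1,e_2,e_3)$. Modulo holomorphic terms, Eqs.~\eqref{Phi} and \eqref{Y} give
\begin{equation}\label{entry}
\ell Y_3(e_1,e_2,e_3)\equiv(\rho b-y)\Phi_{12},\qquad
\rho=\frac{\ph_{12}-\delta\ph}{\omega_{12}-\delta\omega}=\frac{\ph_1'-\ph_3'}{v_1-v_3}+O(\sigma).
\end{equation}
Both assertions follow if $\Phi_{12}$ is holomorphic. This is so when $0\notin C$. It is also so under (H3)(b), by (P), because $F_2(e_p,e_{-p})$ then lies in the range of $L(0)$.

In the remaining case the origin is a smooth point of $C$, and $\Phi_{12}$ has a simple pole. The kernel of $L(0)$ is spanned by one vector $r$, and the residue is a nonzero multiple of $r$.

Parametrize $C$ near the origin by $\tau$, and extend $r$ to a holomorphic eigenvector $r(\tau)$. Apply Eq.~\eqref{quad} to $r(\tau)$, divide by $\tau$, and let $\tau\to0$. Since $\ph(0)=0$, we get
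\begin{equation}\label{yr}
y(0)r=\rho_0\,b(0)r,\qquad\rho_0=\frac{\dot\ph-\ph_3'\dot k}{\dot\omega-v_3\dot k},
\end{equation}
where dots denote $\tau$ derivatives at the origin. So the residue in Eq.~\eqref{entry} is a nonzero multiple of $(\rho(0)-\rho_0)\,b(0)r$.

Now take $Y=X$, for which this residue vanishes. The number $\rho_0$ does not depend on $p_1$, whereas $\rho(0)$ does, because $\Gamma$ is not a line. Hence $b(0)r=0$.

It follows that $b\Phi_{12}$ is holomorphic, and Eq.~\eqref{Phi} shows that $\Phi_{123}$ has at most a simple pole. By Eq.~\eqref{yr}, the residue in Eq.~\eqref{entry} vanishes for every $\ph$ under consideration.
\end{proof}

\subsection{Resonances of three waves}

We now prove Theorem~\ref{T3}. The group $\operatorname{Aut}(\C/K_0)$ preserves the symmetric relation $\sim$. By (H1) it acts transitively on the transcendental points of $C$. By (T), the set $I(p)=\{q:q\sim p\}$ is finite. By (R),
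\begin{equation}\label{add}
p\sim q\quad\Longrightarrow\quad\psi(p+q)=\psi(p)+\psi(q).
\end{equation}

An interacting pair $(p_1,p_2)$ is a generic point, over $K_0$, of a component of the curve $P(p_1+p_2)=0$ in $C\times C$. Both $k_1$ and $k_2$ are nonconstant on this component. So it has a local equation $\xi_{12}(k_1,k_2)=0$ whose two partial derivatives are nonzero.

Let $p(k)=(k,\omega(k))$ be the branch of $C$ through $p_1+p_2$. Near the pair we have
\begin{equation}\label{pole}
\Phi_{12}=f_{12}\,e_{p(k_{12})}+\text{holomorphic},\qquad f_{12}=\xi_{12}^{-\nu}\times\text{unit},\quad\nu\ge1,
\end{equation}
and $(\omega_{12}-\omega(k_{12}))f_{12}$ is holomorphic. The next lemma plays the role of a Jacobi identity.

\begin{lemma}\label{jacobi}
Suppose that $p_1\sim p_2$, that $p_1+p_2\sim p_3$, and that $p_3\ne-p_1,-p_2$. Then $p_i\sim p_3$ and $p_i+p_3\sim p_j$, either for $(i,j)=(1,2)$ or for $(i,j)=(2,1)$.
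\end{lemma}

\begin{proof}
Work near $(p_1,p_2,p_3)$, with coordinates $k_1,k_2,k_3$. If $p_i+p_3$ were in $K_0^2$, translation by it would send the transcendental point $p_j$ into $C$. It would then preserve $C$, and be zero by (T). So each sum of two of the points is either off $C$ or transcendental. Consequently $\Phi_{ij}$ is holomorphic unless $p_i\sim p_j$.

No trivial component passes through our point. By (R) and Lemma~\ref{many}, the poles of $\Phi_{123}$ lie on the surfaces $\xi_{ij}=0$ of the interacting pairs. These surfaces are distinct.

For an interacting pair $ij$, with remaining index $l$, put $g_{ij}=\Phi(p(k_{ij}),p_l)$. We claim that
\begin{equation}\label{factor}
\Phi_{123}-f_{ij}g_{ij}\quad\text{has no pole along }\xi_{ij}=0 .
\end{equation}
At a generic point of this surface, $\omega_{123}-L(k_{123})$ is invertible by (T). There, modulo holomorphic terms,
\[
\Phi_{123}\equiv f_{ij}\,(\omega_{123}-L(k_{123}))^{-1}F_2(e_{p(k_{ij})},e_l).
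\]
Replacing $\omega_{123}$ by $\omega(k_{ij})+\omega_l$ turns the right side into $f_{ij}g_{ij}$. The change is a holomorphic multiple of $(\omega_{ij}-\omega(k_{ij}))f_{ij}$, which proves \eqref{factor}.

If the lemma fails, then $g_{i3}$ is holomorphic for each interacting pair $i3$. Subtract these terms $f_{i3}g_{i3}$ from $\Phi_{123}$. By \eqref{factor}, the difference $\Theta$ has poles only on $\xi_{12}=0$, of order at most $\nu$. Hence $\Theta/f_{12}$ is holomorphic, and its restriction to $\xi_{12}=0$ equals $g_{12}$. But this restriction has a pole as a function of $k_3$, because $p_1+p_2\sim p_3$. This is a contradiction.
\end{proof}

Form a directed graph on the transcendental points, with an edge $q\to q+d$ whenever $q\sim d$. We call $d$ the \emph{step} of the edge. A \emph{geodesic} is a shortest directed path $q_0,\dots,q_s$ between its endpoints. Its steps are $d_j=q_j-q_{j-1}$.

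Apply Lemma~\ref{jacobi} to $q_{j-1},d_j,d_{j+1}$. On a geodesic, two consecutive steps can neither cancel nor be merged into one. We conclude that
\begin{equation}\label{swap}
d_j\text{ and }d_{j+1}\text{ can be interchanged unless }d_{j+1}=-q_{j-1}.
\end{equation}
In the exceptional case the path runs $q\to q+d\to d$, and Eq.~\eqref{add} gives $\psi(-q)=-\psi(q)$.

Call a step of a geodesic \emph{ordinary} if it belongs to $I(q_0)\cup\{-q_0\}$.

\begin{lemma}\label{geo}
If a step $d_i$ of a geodesic is not ordinary, then $d_i=-q_l$ for some $l$ with $1\le l\le i-2$. In this case
\[
\tilde q_j\in\Z\tilde q_{l-1}+\Z\tilde q_l\qquad\text{for all }j\ge l-1 .
\]
\end{lemma}

\begin{proof}
Move $d_i$ toward the front by \eqref{swap}, stopping if the exceptional case occurs. It cannot reach the front, since $d_i\notin I(q_0)$. So $d_i=-q_l$ with $l\le i-2$, and $l\neq0$ by assumption.

The same argument applies to any geodesic obtained by rearranging the steps. Each such geodesic therefore passes through $q_l$, necessarily in position $l$.

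Now take $j>l$ and move $d_j$ toward position $l$. If it arrives, then $q_{l-1}+d_j=q_l$, so $\tilde d_j=\tilde q_l-\tilde q_{l-1}$. If it is stopped earlier, then $\tilde d_j=-\tilde q_h$ for some $h$ with $l-1\le h\le j-2$. Since $\tilde q_j=\tilde q_{j-1}+\tilde d_j$, the assertion follows by induction on $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $\Delta(p)$ be the set of points that can be reached from $p$, including $p$.

\emph{Finiteness.} Suppose that $\Delta(p)$ is infinite. By K\"onig's lemma there is an infinite path from $p$ all of whose initial segments are geodesics. A given step $d$ occurs in it only finitely often, because $I(d)$ is finite and the vertices are distinct. So some step is not ordinary. Lemma~\ref{geo} then puts infinitely many points of $\tC$ in a plane, which is impossible.

Thus $\Delta(p)$ is finite. By transitivity its size does not depend on $p$. Hence $q\in\Delta(p)$ implies $\Delta(q)=\Delta(p)$, and these sets form a partition. If $p\sim q$, then $p+q\in\Delta(p)\cap\Delta(q)$. So $p$, $q$ and $p+q$ lie in the same set $\Delta$.

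\emph{The inner product.} The elements of $\operatorname{Aut}(\C/K_0)$ that preserve $\Delta$ induce a finite group $G$. It acts transitively on $\Delta$ and linearly on $\Z\Delta$. Choose a $G$-invariant positive definite inner product on $\Z\Delta\otimes\mathbb R$, scaled so that $(p,p)=2$ on $\Delta$. Then $p\sim q$ implies $(p,q)=-1$.

Along a geodesic from $p=q_0$, put $a_j=(p,q_j)$. An ordinary step lowers $a_j$ by $1$ or $2$. Any other step changes it by some earlier value $-a_l$. Hence all inner products in $\Delta$ are integers.

\emph{Reflections.} We claim that
\begin{equation}\label{refl}
p,q\in\Delta,\quad(p,q)=1\quad\Longrightarrow\quad q-p\in I(p).
\end{equation}
Otherwise there is a geodesic from $p$ to $q$, of length $s\ge2$, with $a_s=1$. Its steps are not all ordinary, since then $a_s\le0$. Choose the least $l\ge1$ for which $-q_l$ is a step that is not ordinary. Then $s\ge l+2$, and $d_1,\dots,d_{l+1}$ are ordinary.

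Since $(q_{l-1},q_l)=1$, the vectors of square length $2$ in $\Z q_{l-1}+\Z q_l$ form a regular hexagon. By Lemma~\ref{geo}, the path $q_{l-1},\dots,q_s$ runs around this hexagon. Thus $q_{j+1}=q_j-q_{j-1}$ for $j\ge l$.

A geodesic cannot run through all six vertices $h_0,\dots,h_5$ of such a hexagon. Indeed, its last step would be $h_5-h_4=h_0$. Then $h_0\sim h_4$, and $h_0\to h_5$ would be an edge. Hence $s\le l+3$.

The step $d_{l+1}=-q_{l-1}$ is ordinary, so $a_{l-1}\ge1$. Since $a_{l+2}=-a_{l-1}$ and $a_{l+3}=-a_l$, the condition $a_s=1$ forces $s=l+3$ and $a_l=-1$. Then $a_{l+1}=-1-a_{l-1}$, which is at least $-2$. This gives $a_{l-1}=1$ and $q_{l+1}=-p$. As the initial steps are ordinary, $a_{l-1}=1$ means $l=2$. But then $q_0,\dots,q_5$ runs through the whole hexagon. This contradiction proves \eqref{refl}.

If $p\sim q$, then \eqref{refl} applied to $p+q$ and $p$ shows that $-q\in I(p+q)\subset\Delta$. By transitivity, $\Delta=-\Delta$. If $(p,q)=-1$, then \eqref{refl} applied to $p$ and $-q$ gives $p+q\in\Delta$. Applied to $p$ and $p+q$, it then gives $p\sim q$.

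So $\Delta$ is closed under its reflections and is a simply laced root system, with the stated description of $\sim$. It is irreducible because it is connected by edges, and the endpoints of an edge are not orthogonal.
\end{proof}

\begin{lemma}\label{simple}
If some pair interacts, then $\tC=-\tC$, and $\nu=1$ in Eq.~\eqref{pole} for every interacting pair.
\end{lemma}

\begin{proof}
Let $p\sim q$. Then also $p+q\sim-q$, so Eq.~\eqref{add} gives $\psi(-q)=-\psi(q)$. As $q$ is transcendental, $\tC=-\tC$.

Work near $(p_1,p_2,p_3)=(-q,p+q,q)$. The pair $23$ has inner product $1$, so it does not interact. As in Lemma~\ref{jacobi}, $\Phi_{23}$ is holomorphic. The poles of $\Phi_{123}$ therefore lie on $\xi_{12}=0$ and on the trivial component $k_1+k_3=0$. Property \eqref{factor} for the pair $12$ holds as before.

By Lemma~\ref{trivial}, $(k_1+k_3)\Phi_{123}/f_{12}$ is holomorphic. Restrict it to $\xi_{12}=0$, fix $p_1$ and $p_2$, and let $p_3$ vary. This shows that $\Phi(p,p_3)$ has at most a simple pole at $p_3=q$.
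\end{proof}

\section{Construction of symmetries and conservation laws}\label{construction}

\subsection{Formal symmetries}\label{formal}

Call a polynomial $\ph(k,\omega)$ \emph{admissible} if it satisfies the following conditions:
\begin{itemize}
\item[(A1)] $\ph(0)=0$;
\item[(A2)] if $C=c-C$ for some $c\in\C^2$, then $\ph(p)+\ph(c-p)=\ph(c)$ on $C$;
\item[(A3)] $\ph(p+q)=\ph(p)+\ph(q)$ whenever $p\sim q$.
\end{itemize}
By (T), there is at most one $c$ as in (A2).

\begin{lemma}\label{extend}
For each admissible $\ph$ there is a formal symmetry with linear part $\hat\ph=\ph(k,L(k))$.
\end{lemma}

\begin{proof}
If $\tC=-\tC$, then $\ph$ is odd on $C$. So by (R) and Lemmas~\ref{many} and~\ref{trivial}, it is enough to show that $Y_2$ is polynomial. By (R) and (T), a polar curve of $Y_2$ is either a line $k_i=0$ or a curve on which both $k_1$ and $k_2$ are nonconstant.

Consider first the line $k_1=\sigma=0$, and use Eq.~\eqref{quad}. If $p_0$ and $p$ lie on different branches, then $L(0)-\delta\omega$ is invertible for generic $p$, by (T). If they lie on the same branch, then $(L(\sigma)-\delta\omega)^{-1}$ has at most a simple pole, by (P). Moreover,
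\[
\hat\ph(\sigma)-\delta\ph=Q(\sigma)(L(\sigma)-\delta\omega)+\ph(\sigma,\delta\omega)-\delta\ph
\]
with $Q$ holomorphic. The last two terms are $O(\sigma)$, by (A1). In both cases $y$ is holomorphic.

On a curve of the second kind, choose a point with $k_1,k_2\notin K_0$, and any points $p_1,p_2\in C$ above it. The matrix $\ph(p_{12})-\hat\ph(k_{12})$ is a polynomial multiple of $\omega_{12}-L(k_{12})$. So, modulo holomorphic terms,
\[
Y_2(e_1,e_2)\equiv\big(\ph(p_1)+\ph(p_2)-\ph(p_1+p_2)\big)\Phi_{12}.
\]
If $\Phi_{12}$ is singular, then either $p_1\sim p_2$, or $p_1+p_2=c\in C\cap K_0^2$ and $C=c-C$. The scalar factor vanishes along the polar curve, by (A3) or (A2) respectively.

It remains to see that the pole is simple. For $p_1\sim p_2$ this is Lemma~\ref{simple}, and for $c=0$ it is (P). If $c\ne0$, then (H3)(a) must hold. The reflection $p\mapsto c-p$ then shows that $c$ is a smooth point of $C$, and the argument for (P) applies at $c$.
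\end{proof}

\begin{lemma}\label{infinite}
The admissible polynomials restrict to an infinite-dimensional space of functions on $C$.
\end{lemma}

\begin{proof}
Suppose first that no pair interacts. Take the polynomials in $k$ that vanish at $k=0$. If $C=c-C$, require also that they be odd about the wave number of $c/2$. These are admissible.

Otherwise $C=-C$. Fix a set $\Delta$ and its group $G$. Then $G$ acts on the field $K$ generated over $K_0$ by the coordinates $k_p,\omega_p$ of the points $p\in\Delta$. Interacting points are algebraic over one another, so $K$ is a function field of one variable.

Choose a place $o$ of $K$ at which some $k_p$ has a pole. Let $\tau$ be a local parameter at $o$, and let $a\ge1$ be the largest pole order of the $k_p$ there. The leading coefficient
\[
\lambda(p)=(\tau^ak_p)(o)
\]
is a nonzero additive function on $\Z\Delta$. By the Riemann--Roch theorem, for each large $N$ there is $h=\tau^{-N}+\cdots\in K$ with no pole except $o$. Define
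\begin{equation}\label{average}
\ph_p=\sum_{g\in G}\lambda(g^{-1}p)\,g(h),\qquad p\in\Delta .
\end{equation}

This expression is additive and odd in $p$, and $g(\ph_p)=\ph_{gp}$. An automorphism of $\C$ that fixes $K_0(p)$ preserves $\Delta$, and so fixes $\ph_p$. Hence $\ph_p=\ph(p)$ for a rational function $\ph$ on $C$ defined over $K_0$. By equivariance, $\ph$ is the same for all $p\in\Delta$. By transitivity, it is odd and satisfies (A3) everywhere.

A nonzero term of \eqref{average} has a pole only at the place $go$. The condition $\lambda(g^{-1}p)\ne0$ implies that $k_p$ also has a pole there. Thus $\ph$ is regular on the normalization of the affine curve $C$.

For $g$ fixing $o$, write $g(\tau)=\chi(g)\tau+\cdots$. The coefficient of $\tau^{-N}$ in $\ph_p$ is $\lambda(p)\sum_{go=o}\chi(g)^{a-N}$. It is nonzero when $\lambda(p)\ne0$ and $N\equiv a\pmod{|G|}$. So the functions $\ph$ span an infinite-dimensional space.

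The restrictions of polynomials have finite codimension among the regular functions on the normalization. An infinite-dimensional subspace is therefore represented by polynomials. Taking their odd parts does not change them on $C$, and gives (A1) and (A2).
\end{proof}

\subsection{Order and convergence}

The next two lemmas use only (H1) and (H2).

\begin{lemma}\label{order}
A formal symmetry depends on only finitely many of the variables $u^i_a$.
\end{lemma}

\begin{proof}
Put $W=\operatorname{diag}(D_x^{w_i})$, and form the pseudodifferential operators
\[
\mathcal F=W^{-1}F'W=AD_x^n+BD_x^{n-1}+\cdots,\qquad\mathcal Y=W^{-1}Y'W .
\]
Let $D_Y$ be the derivative along the flow of $Y$. Linearizing Eq.~\eqref{symm} gives
\begin{equation}\label{lin}
D_tY'-[F',Y']=D_YF' .
\end{equation}
Hence $D_t\mathcal Y-[\mathcal F,\mathcal Y]$ has order at most $n$.

Let $r\ge1$ bound the order of the constant-coefficient part of $\mathcal Y$. Suppose that some homogeneous part of $\mathcal Y$ has order $\mu>r$, and take the one of least degree $j\ge1$. Modulo terms of degree greater than $j$, we have
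\[
\mathcal Y=yD_x^\mu+y_1D_x^{\mu-1}+\cdots,
\]
where $y\ne0$ is homogeneous of degree $j$. Since $\mu\geq2$, the terms of orders $\mu+n$ and $\mu+n-1$ give
\[
[A(0),y]=0,\qquad\delta_{n1}D_t^0y-nA(0)D_xy-[B(0),y]=[A,y_1].
\]
Here $D_t^0$ is the derivative along $u_t=Lu$, and $\delta_{n1}$ is the Kronecker symbol.

Multiply the second equation on both sides by a spectral projector of $A$. This projector is analytic by (H2), and the right side drops out. For the diagonal block $y_c$ belonging to an eigenvalue $c$ of $A(0)$, we obtain
\[
(\delta_{n1}D_t^0-ncD_x)y_c=[B_c,y_c]
\]
with a constant matrix $B_c$.

On $j$ plane waves, the operator on the left is multiplication by $\sum_i(\delta_{n1}\omega_i-nck_i)$. This function is nonconstant, by (H1) if $n=1$, and because $c\ne0$ if $n\ge2$. Generically it is not an eigenvalue of $\operatorname{ad}B_c$. So every $y_c$ vanishes, which contradicts $y\ne0$. Thus $\mathcal Y$ has order at most $r$.
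\end{proof}

\begin{lemma}\label{conv}
Every formal symmetry converges near the origin.
\end{lemma}

\begin{proof}
Let $Y$ depend only on $u,\dots,u_R$. Choose a generic point $p_*\in C$ with $k_*\ne0$. If $n=1$, require also that $\omega_*/k_*$ is not an eigenvalue of $A(0)$. Let $U\subset\C^2$ be a small closed ball about $p_*$.

The vectors $(e_p,ke_p,\dots,k^Re_p)$ with $p\in C\cap U$ span $\C^{m(R+1)}$. Indeed, a polynomial row vector in $k$ that annihilates these $e_p$ annihilates $e_p$ on all of $C$, by (H1), and so is zero. Choose points $p_l\in C\cap U$ that give a basis, and restrict Eq.~\eqref{symm} to the jets at $x=0$ of the functions
\begin{equation}\label{z}
u=\sum_lz_l\,e_{p_l}e^{k_lx}.
\end{equation}

The $z_l$ are linear coordinates on the space of $R$-jets, and $D_x$ becomes $\mathcal D=\sum k_lz_l\partial_{z_l}$. The restricted equation has the form
\begin{equation}\label{restricted}
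\Big(\sum_l\omega_lz_l\partial_{z_l}-L(\mathcal D)\Big)Y=-\sum_lf_l(z)\partial_{z_l}Y+\sum_aE_a(z)\mathcal D^aY .
\end{equation}
Here $f_l=O(|z|^2)$ and $E_a=O(|z|)$ are analytic. The $(i,j)$ entry of $E_a$ vanishes for $a>n+w_i-w_j$.

On a monomial $z^\alpha$ of degree $N$, the operator on the left is $N\bar\omega-L(N\bar k)$, where $(\bar k,\bar\omega)=\sum\alpha_lp_l/N$ lies in $U$. After conjugation by $\operatorname{diag}((N\bar k)^{w_i})$ it becomes
\[
N^n\big(\delta_{n1}\bar\omega-\bar k^nA(0)+O(1/N)\big).
\]
For large $N$, the matrix in parentheses has a uniformly bounded inverse.

Let $\|\cdot\|$ be the sum of the absolute values of the coefficients of a polynomial in $z$, and put $\eta_N=\sum_iN^{-w_i}\|Y_N^i\|$. On polynomials of degree at most $N$, the operators $\partial_{z_l}$ and $\mathcal D$ have norm $O(N)$. The terms of degree $N$ in Eq.~\eqref{restricted} therefore give
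\[
N^n\eta_N\le c_1N^n\sum_{j=1}^{N-1}c_2^{\,j}\,\eta_{N-j}
\]
for all large $N$, with constants $c_1,c_2$. By induction, $\eta_N$ grows at most exponentially.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
In case (i) every polynomial $\ph$ gives a formal symmetry. In case (ii), Lemmas~\ref{extend} and~\ref{infinite} give an infinite-dimensional space of formal symmetries. By Lemmas~\ref{order} and~\ref{conv}, they are local analytic symmetries. By Lemma~\ref{split} all symmetries commute and are determined by their linear parts. Hence the orders are unbounded.
\end{proof}

\subsection{Conserved densities}

\begin{proof}[Proof of Theorem \ref{T2}]
For a Hamiltonian system we have
\begin{equation}\label{ham}
F'J+JF'^*=0 .
\end{equation}
So $J$ maps multipliers that vanish at the origin to symmetries. It is injective on series without constant term, since $\det J(k)\not\equiv0$.

Every multiplier satisfies $L(0)^T\Lambda(0)=0$, by Eq.~\eqref{mult}. Hence $m_0+3$ independent multipliers give three independent symmetries. We may therefore assume that a symmetry $X$ as in Theorem~\ref{T1} exists.

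At $u=0$, Eq.~\eqref{ham} gives $L(-k)^T=-J(k)^{-1}L(k)J(k)$, so $C=-C$. The proof of Theorem~\ref{T1} then provides symmetries $Y$ for an infinite-dimensional space of polynomial functions $\ph$ that are odd on $C$. By passing to a subspace of finite codimension, we may assume that $J(k)^{-1}\ph(k,L(k))$ is polynomial. We show that each such $Y$ equals $J\Lambda$ for a multiplier $\Lambda$.

Put $\mathcal K=Y'J+JY'^*$. Its constant-coefficient part vanishes because $\ph$ is odd. Eqs.~\eqref{lin} and \eqref{ham} give
\[
D_t\mathcal K=F'\mathcal K+\mathcal KF'^* .
\]
Suppose that the lowest nonzero part of $\mathcal K$ has degree $j\ge1$. Evaluate its coefficients on plane waves $p_1,\dots,p_j$, and let it act on a wave with wave number $k$. With $S=\{1,\dots,j\}$, the resulting matrix $\kappa$ satisfies
\[
(\omega_S-L(k+k_S))\kappa-\kappa L(-k)^T=0 .
\]
This has a nonzero solution only if $p+p_S\in C$ for some $p\in C$ above $k$. By (T), that fails generically. Hence $\mathcal K=0$.

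For $N\ge2$, put $k_0=k_1+\dots+k_N$, and write $M(k_1)$ for the matrix $Y_N(\cdot,v_2,\dots,v_N)$. The equation $\mathcal K=0$ says that
\[
J(k_0)^{-1}M(k_1)=-M(-k_0)^TJ(k_1)^{-1}.
\]
The denominator on the left is a polynomial in $k_0$, and that on the right is a polynomial in $k_1$. These variables are independent, so both sides are polynomial. Thus $Y=J\Lambda$ for a formal series $\Lambda$ of differential polynomials.

We have $\det J(D_x)\,\Lambda=\operatorname{adj}J(D_x)\,Y$. A nonzero scalar operator with constant coefficients does not lower differential order, so $\Lambda$ has finite order. Use the coordinates \eqref{z}, with $R$ at least this order. There $\det J(D_x)$ multiplies a monomial of degree $N$ by $\det J(N\bar k)$, which is bounded away from zero for large $N$. Hence $\Lambda$ converges.

Finally,
\[
J(\Lambda'-\Lambda'^*)J=\mathcal K=0,\qquad J(D_t\Lambda+F'^*\Lambda)=D_tY-F'Y=0 .
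\]
So $\Lambda$ solves the determining system \eqref{mult}, and the construction formula gives a local analytic conserved density. These multipliers span an infinite-dimensional space and have unbounded order.

The Poisson bracket of two of the conserved quantities has the commutator of their symmetries as its Hamiltonian vector field, up to sign \cite{Ol}. This commutator is zero. The density of the bracket has no constant or linear term, so the injectivity of $J$ shows that the bracket vanishes.
\end{proof}

\end{document}
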